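\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{utheorem}{Theorem}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title[Pseudomoments of real order]{Pseudomoments of the Riemann zeta-function: second terms and negative moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a two-term asymptotic formula for the $2k$-th pseudomoment of the Riemann zeta-function for real $k>0$, and the leading term for $-1<k<0$. The formula of Conrey and Gamburd holds, with its error term, for every real $k\ge1$. For $0<k<1$ the second term is a multiple of $(\log\log X)^{-(1+k)/2}$, where $X$ is the length of the partial sum. For $-1<k<0$ a term of this shape is the main term. For $k\le-1$ the pseudomoment is infinite.
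\end{abstract}
\maketitle

\section{Introduction}

\subsection{Moments and pseudomoments}
The mean value of $|\zeta(\frac12+it)|^{2k}$ on $[0,T]$ is expected to be asymptotic to $(\log T)^{k^2}$ times two constants. One comes from random matrix theory \cite{KS}. The other is the arithmetic factor $a_k$ in the expansion
\begin{equation}\label{e:ab}
\sum_{m\ge1}\frac{d_k(m)^2}{m^{1+s}}=\frac{a_k}{s^{k^2}}\bigl(1+b_ks+O(s^2)\bigr).
\end{equation}
With $\gamma$ denoting Euler's constant,
\begin{align*}
a_k&=\prod_p\Bigl(1-\frac1p\Bigr)^{k^2}\sum_{j\ge0}\frac{d_k(p^j)^2}{p^j},\\
b_k&=k^2\gamma+\sum_p\log p\,\Bigl(\frac{k^2}{p-1}-\frac{\sum_jj\,d_k(p^j)^2p^{-j}}{\sum_jd_k(p^j)^2p^{-j}}\Bigr).
\end{align*}
Conrey and Gamburd replaced $\zeta$ by a partial sum and studied the \emph{pseudomoments}
\[
\Psi_k(X)=\lim_{T\to\infty}\frac1T\int_0^T\Bigl|\sum_{m\le X}m^{-1/2-it}\Bigr|^{2k}dt .
\]
\begin{utheorem}[Conrey and Gamburd \cite{CG}]
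If $k$ is a positive integer and $\gamma_k$ is the volume of the set of $k\times k$ doubly substochastic matrices, then
\begin{equation}\label{e:cg}
\Psi_k(X)=a_k\gamma_k(\log X)^{k^2}+O\bigl((\log X)^{k^2-1}\bigr).
\end{equation}
\end{utheorem}
For integral $k$ this is a problem about a multiple Dirichlet series, and lower terms are accessible by methods such as \cite{dlB}. See also \cite{HL}.

\subsection{Pseudomoments and random multiplicative functions}
Let $f$ be completely multiplicative, with the $f(p)$ independent and uniform on the unit circle. By the Kronecker--Weyl theorem,
\begin{equation}\label{e:def}
\Psi_k(X)=\E|S(X)|^{2k},\qquad S(X)=\sum_{m\le X}\frac{f(m)}{\sqrt m}.
\end{equation}
For $k<0$ we take \eqref{e:def} as the definition, so that $\Psi_k$ is always a moment of the limiting distribution of the partial sum.

Bondarenko, Heap and Seip \cite{BHS} proved that $\Psi_k(X)\gg(\log X)^{k^2}$ for all $k>0$, with a matching upper bound for $k>1/2$. Gerspach \cite{Ge} obtained the upper bound in the remaining range. Powers of $\zeta$ and other Euler products are treated in \cite{BBSSZ,GL,Ham}, and large $k$ in \cite{BH}. For non-integral $k$ these works concern orders of magnitude.

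\subsection{Characteristic polynomials and a Gaussian model}
In \cite{CG} the factor $\gamma_k$ is also obtained from truncated characteristic polynomials of large unitary matrices. By \cite{DS}, the characteristic polynomial converges to $\exp\sum_jZ_jz^j$, where the $Z_j$ are independent complex Gaussians of variance $1/j$. This series is studied in \cite{NPS,SZ}. We use a continuous version, which has an exact scaling symmetry.

Let $Z$ be circularly symmetric complex Gaussian noise on $(0,\infty)$ with $\E|Z(du)|^2=du/u$. For $a>0$ define a finite sum of multiple Wiener integrals,
\[
P^{(a)}(x)=\sum_{r\ge0}\frac1{r!}\int_{\substack{u_1,\dots,u_r>a\\u_1+\dots+u_r\le x}}Z(du_1)\cdots Z(du_r),
\]
the term $r=0$ being $1_{x\ge0}$. Put $P=P^{(1)}$. The process $P^{(a)}(a\,\cdot)$ has the same law as $P$.

\subsection{Pseudomoments of real order}
The cases $k=0,1$ are elementary and are excluded from now on. Write $L=\log X$ and
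\[
\cE_k(L)=\begin{cases}(\log L)^{-(1+k)/2},&-1<k<1,\\ L^{(k-1)^2},&1<k<3/2,\\ L^{1/4}\log L,&k=3/2,\\ L^{k^2-2},&k>3/2.\end{cases}
\]

\begin{theorem}\label{t:main}
For real $k>0$ the limit
\[
\gamma_k=e^{\gamma k^2}\lim_{x\to\infty}x^{-k^2}\,\E|P(x)|^{2k}
\]
exists and is positive. As $X\to\infty$ the following hold.

\textup{(a)} If $k>1$, then
\[
\Psi_k(X)=a_k\gamma_k\bigl(L^{k^2}+kb_kL^{k^2-1}\bigr)+O(\cE_k(L)).
\]

\textup{(b)} If $0<k<1$, then
\[
\Psi_k(X)=a_k\gamma_k(\log X)^{k^2}+\frac{c_k+o(1)}{(\log\log X)^{(1+k)/2}} .
\]
The function $c_k$ is real-analytic on $(0,1)$ and tends to $-\infty$ as $k\downarrow0$. In particular its zeros, if there are any, are isolated.

\textup{(c)} If $-1<k<0$, then $\Psi_k(X)\sim c_k(\log\log X)^{-(1+k)/2}$ for some $c_k>0$.

\textup{(d)} If $k\le-1$, then $\Psi_k(X)=\infty$ for all large $X$.
\end{theorem}

Thus \eqref{e:cg} holds for every real $k\ge1$, and for integers the two definitions of $\gamma_k$ agree. The error term in \eqref{e:cg} fails for every $k\in(0,1)$ with $c_k\ne0$, although the true error still tends to zero.

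The exponent $(1+k)/2$ has the following heuristic explanation. The logarithms of the moduli of the partial Euler products at $\frac12$ form a random walk with $\log\log X$ steps. It stays bounded above with probability of order $(\log\log X)^{-1/2}$. When it does, $S(X)$ behaves like $X^{-1/2}\sum_{m\le X}f(m)$, which has size $(\log\log X)^{-1/4}$ by Harper's theorem \cite{Har}.

In Sections \ref{s:model} and \ref{s:small} we estimate mixed moments in the Gaussian model. In Section \ref{s:geo} scaling yields a differential equation for $\E|P(L)|^{2k}$. In Section \ref{s:proof} we replace the noise by the primes, one block at a time.

Several ideas come from earlier work. The link with critical multiplicative chaos is due to Harper \cite{Har}, the Gaussian approximation of random Euler products to Saksman and Webb \cite{SW}, and the dyadic decomposition near the central point appears in \cite{Ge}. Proposition \ref{p:limit} is a version, on a rare event, of limit theorems of Gorodetsky and Wong \cite{GW2} and of Atherfold and Najnudel \cite{AN}. We prove it by Gaussian integration by parts, in the manner of \cite{NN}. Splitting off a radial walk and conditioning on its maximum is a device from Liouville theory \cite{DKRV}.

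\section{The Gaussian model}\label{s:model}
Throughout, $L$ is large and $n=\lfloor\log L\rfloor-1$. Implied constants, and constants $C$, may depend on fixed exponents. We partition $\R$ into
\[
\cI_0=\{|t|>e^{-1}\},\qquad \cI_n=\{|t|\le e^{-n}\},
\]
and $\cI_j=\{e^{-j-1}<|t|\le e^{-j}\}$ for $0<j<n$.

\subsection{Multipliers}
The process $P$ equals $1$ on $[0,1]$ and has orthogonal increments. For $\Re s>0$,
\[
F(s):=\int_{[0,\infty)}e^{-sx}\,dP(x)=\exp\int_1^\infty e^{-su}Z(du).
\]
The law of $F$ is invariant under vertical translation. For $q\ge1$ and deterministic $h$,
\begin{equation}\label{e:hyp}
\Bigl\|\int_{(0,L]}h\,dP\Bigr\|_{2q}^2\le qL^{q-1}\int_0^L|h|^2 .
\end{equation}
Indeed, Janson's inequality \cite{Ja} says that $\|\sum Q_r\|_{2q}^2\le\sum q^r\|Q_r\|_2^2$ for homogeneous holomorphic Gaussian polynomials $Q_r$ of degree $r$. Here the right side is $\int|h|^2\omega$, where $\delta_0+\omega(u)du$ is the convolution exponential of $q1_{u>1}du/u$. For $u>1$ we have $u\omega(u)\le q(1+\int_1^u\omega)$, so $\omega(u)\le qu^{q-1}$ by Gronwall's lemma.

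A \emph{multiplier} is a function $G$ holomorphic on $\Re s\ge-1$ such that
\[
\|G\|=\sup_{\Re s\ge-1}|G(s)|(1+|s|)^{-1/4}<\infty .
\]
The letter $D$ always denotes a multiplier with $D(0)=0$. Let $h_G$ be the function on $[0,\infty)$ with Laplace transform $G(s)/s$. We have $|D(s)/s|\ll\|D\|(1+|s|)^{-3/4}$, and hence $\int|h_D|^2e^{2x}dx\ll\|D\|^2$ by the Paley--Wiener theorem. Also $h_G=G(0)+h_{G-G(0)}$.

Let $P_G=h_G*dP$, a function defined almost everywhere with Laplace transform $G(s)F(s)/s$. Put
\[
Y_G=Y_G(L)=G(0)+\int_{(0,L]}h_G(L-u)\,dP(u),
\]
\[
V_G=\frac1L\int_0^L|P_G|^2,\qquad \Sigma_G=|Y_G|^2+V_G .
\]
Thus $Y_1=P(L)$. For $G(s)=e^{-us}$ with $u\ge0$ we have $Y_G=P(\max(L-u,0))$. Plancherel's theorem gives
\begin{equation}\label{e:K}
V_D\ll\|D\|^2K_{3/2},\qquad K_\alpha:=\frac1L\int_\R\frac{|F(1/L+it)|^2}{(1+|t|)^\alpha}\,dt .
\end{equation}

\subsection{Integration by parts}
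Replacing $Z(du)$ by $Z(du)+z\eta(u)du$ multiplies $F(s)$ by $\exp(z\int_1^\infty\eta(u)e^{-su}du)$. Let $\partial_\eta$ denote the resulting derivative $\partial/\partial z$ at $z=0$. Then
\[
\partial_\eta P_G=\eta*P_G,\qquad\partial_\eta Y_G=(\eta*P_G)(L),
\]
and $\partial_\eta$ annihilates their complex conjugates. Put
\[
R_G=Y_G-\frac1L\int_{(0,L]}u\,h_G(L-u)\,dP(u).
\]
Then $R_1=L^{-1}\int_0^LP$. By the Cauchy--Schwarz inequality and \eqref{e:hyp},
\begin{equation}\label{e:R}
|R_1|^2\le V_1,\qquad\|R_D\|_{2q}^2\ll\|D\|^2L^{q-3}\quad(q\ge1).
\end{equation}
For $\Phi$ in the Gaussian Sobolev space $\mathbb D^{1,2}$ we have
\begin{equation}\label{e:ibp}
\E\bigl[\overline{(Y_G-R_G)}\,\Phi\bigr]=\E[\partial_\eta\Phi],\qquad \eta(u)=\frac{\overline{P_G(L-u)}}L\,1_{1<u\le L},
\end{equation}
where $\eta$ is substituted after differentiating. To see this, note that only the holomorphic chaos components of $\Phi$ contribute to either side. If their symmetric kernels are $\phi_r$, and those of $Y_G$ are $y_r$, both sides equal
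\[
\frac1L\sum_rr!\int(u_1+\dots+u_r)\,\phi_r\,\overline{y_r}\,\prod_i\frac{du_i}{u_i}.
\]

Call a weight $H\ge0$ \emph{admissible} if $|\partial_\eta H|\ll H\,(L\int|\eta|^2)^{1/2}$ for all $\eta\in L^2[1,L]$. By the inequalities of Young and Cauchy--Schwarz, $V_G$, $\Sigma_G$, $\int_0^{L/2}|P_G|^2$ and their powers are admissible. Each $\Phi$ used below is a locally Lipschitz function of Gaussian polynomials whose derivative has polynomial growth, so \eqref{e:ibp} applies to it.

\begin{lemma}\label{l:ibp}
For these admissible weights $H$,
\begin{align}
\E[H\Sigma_1^q]&\ll\E[HV_1^q]&&(q>0),\label{e:i1}\\
\E[H\Sigma_D^q]&\ll\E[HV_D^q]+\E[H|R_D|^{2q}]&&(q\ge1).\label{e:i2}
\end{align}
\end{lemma}
\begin{proof}
Drop the subscripts and take $\Phi=HY\Sigma^{q-1}$ in \eqref{e:ibp}. Since $L\int|\eta|^2\le V$,
\[
\E[H\Sigma^{q-1}|Y|^2]\ll\E\bigl[H\Sigma^{q-1}(V+|Y|V^{1/2}+|Y||R|)\bigr].
\]
Hence $\E[H\Sigma^q]\ll\E[H\Sigma^{q-1}(V+|R|^2)]$. For $q\ge1$ apply H\"older's inequality. For $q<1$ use $\Sigma^{q-1}\le V^{q-1}$. In \eqref{e:i1} the term $R$ is removed by \eqref{e:R}.
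\end{proof}

\subsection{Mixed moments for $k>1$}
\begin{proposition}\label{p:high}
If $k>1$ and $\|D\|\le1$, then
\[
\E\bigl[|Y_1|^{2k-2}|Y_D|^2\bigr]+\E|Y_D|^{2k}\ll\cE_k(L).
\]
\end{proposition}
\begin{proof}
Put
\[
\rho(t)=\frac{(1+|t|)^{1/2}}{L^{-2}+t^2},\qquad\Omega=\frac1L\int|F(1/L+it)|^2\rho(t)\,dt,
\]
so that $V_1+V_D\ll\Omega$. We first show that $\E\Omega^q\ll L^{q^2}$ for all $q>0$. For $q\ge1$ this follows from Minkowski's inequality, since $\E|F(1/L+it)|^{2q}\asymp L^{q^2}$. For $q<1$ let $\Omega_j$ be the contribution of $\cI_j$. For $t\in\cI_j$ a Gaussian computation gives
\[
\E\bigl[|F(1/L+it)|^2|F(e^{-j})|^{2q-2}\bigr]\asymp Le^{(q^2-1)j}.
\]
As $\int_{\cI_j}\rho\ll e^j$, H\"older's inequality yields
\[
\E\Omega_j^q\le\bigl(\E[\Omega_j|F(e^{-j})|^{2q-2}]\bigr)^q\bigl(\E|F(e^{-j})|^{2q}\bigr)^{1-q}\ll e^{q^2j},
\]
and we sum over $j\le n$.

For the first expectation in the proposition use \eqref{e:i2} with $H=\Sigma_1^{k-1}$, $q=1$, and then \eqref{e:i1} with $H=V_D$. For the second use \eqref{e:i2} with $H=1$. By \eqref{e:hyp} and \eqref{e:R}, the terms containing $R_D$ are $O(L^{k^2-3})$. It remains to bound $\E[K_{3/2}\Omega^{k-1}]$.

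By the Cameron--Martin formula, weighting the measure by $|F(1/L+it_0)|^2$ has the effect of multiplying $|F(1/L+it)|^2$ by
\[
\Bigl|\exp\int_1^\infty e^{-(2/L+i(t-t_0))u}\frac{du}u\Bigr|^2\ll1+\rho(t-t_0).
\]
One of $|t|$ and $|t-t_0|$ is at least $|t_0|/2$, so
\[
\rho(t)(1+\rho(t-t_0))\ll(1+\rho(t_0))(\rho(t)+\rho(t-t_0)).
\]
Translation invariance now gives
\[
\E[K_{3/2}\Omega^{k-1}]\ll L^{(k-1)^2}\int\frac{(1+\rho(t_0))^{k-1}}{(1+|t_0|)^{3/2}}\,dt_0\ll\cE_k(L).\qedhere
\]
\end{proof}

\section{Small values of the Gaussian model}\label{s:small}

\subsection{Critical chaos and random walks}
Kahane's inequality \cite{Ka} states that, for a centred Gaussian field $\Xi$ and a positive measure $\nu$, the expectation of a convex function of $\int e^{\Xi-\E\Xi^2/2}d\nu$ increases with the covariance of $\Xi$. We also use the following known results.

\smallskip
(A) Let $d\ge0$, and let $\Xi$ be a continuous centred Gaussian process on $[0,1]$ with covariance $-2\log(|t-t'|+e^{-d})+O(1)$. For every real $q<1$, uniformly in $d$,
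\[
\E\Bigl(\sqrt{d+1}\int_0^1e^{\Xi(t)-d}\,dt\Bigr)^q\ll1 .
\]
This is \cite[Corollary 6 and its proof]{DRSV} combined with Kahane's inequality. See also \cite{GW1}.

\smallskip
(B) Let $\Xi$ have covariance $-2\log|t-t'|$ plus a smooth function. Let $\Xi_\sigma$ be its convolution, at scale $\sigma$, with a smooth compactly supported probability density $\theta$. As $\sigma\to0$, the measures $\sqrt{\log(1/\sigma)}\,e^{\Xi_\sigma-\E\Xi_\sigma^2/2}dt$ converge vaguely in probability. The limit is non-atomic, has full support, and does not depend on $\theta$. See \cite{JSW} and \cite[Theorems 1.3 and C.2]{La}.

\smallskip
(C) Let $B_j$ be a centred Gaussian random walk with $B_0=0$, let $M_j=\max_{i\le j}B_i$, and let $x,y\ge0$. Then $\sqrt j\,\PP(M_j\le x)$ is $O(1+x)$ and has a positive limit as $j\to\infty$. Moreover
\[
\PP(M_j\le x,\ B_j\ge x-y)\ll(1+x)(1+y)^2(j+1)^{-3/2}.
\]
See \cite[Section 2]{AS}.

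\smallskip
We apply (B) to $\Xi(t)=2\Re\int_1^\infty e^{-itu}Z(du)$, whose convolution with the Poisson kernel is $\log|F(\sigma+it)|^2$. This kernel is not compactly supported, but a comparison as in \cite{JS} extends (B) to it. By truncating the Poisson kernel, choose a mollifier $\theta'$ with $\int_0^\infty|e^{-x}-\widehat{\theta'}(x)|dx/x<\delta$. The joint covariances of the fields smoothed by the pairs (Poisson, $\theta$) and $(\theta',\theta)$ differ by $O(\delta)$. By Kahane's inequality the Laplace functionals of the two pairs of measures differ by $O(\sqrt\delta)$. So the first pair converges in law to two identical copies of the limit in (B), and convergence in probability follows. Since $\sigma\,\E|F(\sigma)|^2$ has a positive limit, we obtain
\begin{equation}\label{e:gmc}
\pi^{-1}\sigma\sqrt{\log(1/\sigma)}\,|F(\sigma+it)|^2dt\longrightarrow\mathfrak m(dt)
\end{equation}
vaguely in probability, where $\mathfrak m$ is non-atomic with full support.

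\subsection{The walk at the central point}
Let $\xi_j=\Re Z((e^{j-1},e^j])$ for $j\ge1$. These variables are independent, of variance $\frac12$. Put $B_j=\xi_1+\dots+\xi_j$ and $M=M_n$, and let $\tau\le n$ be the time at which $B_\tau=M$. Write $F=e^\Lambda F^\circ$, where
\[
\Lambda(s)=\E[\log F(s)\mid\xi]=\sum_{i\ge1}\xi_i\int_{e^{i-1}}^{e^i}e^{-su}\frac{du}u .
\]
Then $F^\circ$ is independent of $\xi$. The $i$-th integral is both $1+O(e^i|s|)$ and $O(e^{-i}/|s|)$.

Fix $\lambda>0$ and let $s=\lambda/L+it$. For $t\in\cI_j$ it follows that
\[
\Lambda(s)=B_j+O(\xi_j^*),\qquad\xi_j^*=\sum_{i\ge1}e^{-|i-j|}|\xi_i| .
\]
It also follows that $\log|F^\circ(s)|^2$ has covariance $-2\log(e^j|t-t'|+e^{j-n})+O(1)$ for $t,t'\in\cI_j$ with $|t-t'|\le1$. Put
\[
W_j=\frac{e^{2j}\sqrt{n-j+1}}L\int_{\cI_j}\frac{|F^\circ(s)|^2}{(1+|t|)^{5/4}}\,dt,
\]
and let $W_j'$ be the contribution of $[e^{-j-1},e^{-j}]$. By (A), uniformly in $j$,
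\begin{equation}\label{e:W}
\E W_j^q\ll1\quad(0<q<1),\qquad\E (W_j')^{-\alpha}\ll1\quad(\alpha>0).
\end{equation}
For $W_0$ we may assume $q>4/5$ and sum over unit intervals.

For $c>0$ let $\Q_c$ be the probability measure with density $e^{-cM}/\E e^{-cM}$. By (C), $\sqrt n\,\E e^{-cM}$ has a positive limit. Under $\Q_c$ the field $F^\circ$ keeps its law and remains independent of $\xi$. Define
\[
I(\lambda)=\frac1{2\pi L}\int_\R\Bigl|\frac{F(s)}{s(s+2)}\Bigr|^2dt,\qquad
\mu_{L,\lambda}(dt)=\frac{\lambda\sqrt n}{\pi L}\Bigl|\frac{F(s)}s\Bigr|^2dt,
\]
and write $I=I(1)$.

\begin{lemma}\label{l:Q}
Fix $c,\alpha,\lambda>0$ and $0<q<1$, and let $\Q=\Q_c$. Then
\begin{equation}\label{e:Q1}
\E_\Q(\sqrt n\,e^{-2M}I)^{-\alpha}\ll1,\qquad\E_\Q(\sqrt n\,K_{5/4})^q\ll1 .
\end{equation}
For $1\le J\le n$,
\begin{equation}\label{e:Q2}
\Q(\tau\ge J)+\E_\Q\bigl(e^{-2M}\mu_{L,\lambda}[-e^{-J},e^{-J}]\bigr)^{3/4}\ll J^{-1/4}.
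\end{equation}
\end{lemma}
\begin{proof}
Replacing $\xi_i$ by $0$ changes $M$ by at most $|\xi_i|$. Hence $\E_\Q e^{\alpha|\xi_i|}\ll1$, and by convexity $\E_\Q e^{\alpha\xi_j^*}\ll1$ for every $\alpha$.

Put $\ell_j=\sqrt{n/(n-j+1)}$ and $p_j=(j+1)^{-3/2}\ell_j$. By the Markov property,
\[
\E[e^{-cM};M-B_j\le y]\le\E[e^{-cM_j};M_j-B_j\le y]\ \PP(M_{n-j}\le y).
\]
Splitting according to $\lceil M_j\rceil$ and using (C), we get
\[
\Q(M-B_j\le y)\ll(1+y)^3p_j .
\]
In particular $\Q(\tau=j)\ll p_j$. Treating $j\le n/2$ and $j>n/2$ separately, we find
\begin{equation}\label{e:sum}
\sum_{J\le j\le n}p_j^{5/6}\ell_j^{3/4}\ll(J+1)^{-1/4}.
\end{equation}
This bounds $\Q(\tau\ge J)$. With H\"older's inequality it also gives $\E_\Q e^{\alpha\xi_\tau^*}\ll\sum p_j^{5/6}\ll1$. Since $\sqrt n\,I\gg e^{2M-C\xi_\tau^*}W_\tau'$, the first bound in \eqref{e:Q1} follows from \eqref{e:W}.

Next, $\mu_{L,\lambda}(\cI_j)\ll\ell_je^{2B_j+C\xi_j^*}W_j$. By H\"older's inequality,
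\[
\E_\Q\bigl(e^{-2M}\mu_{L,\lambda}(\cI_j)\bigr)^{3/4}\ll\ell_j^{3/4}p_j^{5/6},
\]
and \eqref{e:sum} gives \eqref{e:Q2}.

Finally, $\sqrt nK_{5/4}\ll\sum_j\ell_je^{-2j+2B_j+C\xi_j^*}W_j$ and $\ell_j\le\sqrt{j+1}$. Weighting by $e^{\alpha B_j}$ shifts the walk upwards, which decreases $e^{-cM}$. Thus $\E_\Q e^{\alpha B_j}\le e^{\alpha^2j/4}$. By H\"older's inequality the $q$-th moment of the $j$-th term is $O(\sqrt{j+1}\,e^{-2qj+3q^2j/2})$, which is summable.
\end{proof}

\subsection{Negative moments}
Let $G_*(s)=1/(s+2)$ and
\[
U=\frac1L\int_0^{L/2}|P_{G_*}|^2 .
\]
On $[0,1]$ the function $P_{G_*}$ is deterministic and non-zero, so $U\gg1/L$.

\begin{lemma}\label{l:U}
Let $0<\kappa<1$. Suppose that $H\ge0$ satisfies $H(Z+\eta)\le e^{C\int|\eta|}H(Z)$ for all integrable shifts $\eta$. Then $\E[HU^{-\kappa}]\ll\E[HI^{-\kappa}]$.
\end{lemma}
\begin{proof}
The weight $H'=HI^{-\kappa}$ satisfies the same hypothesis. Let $w(t)$ be the probability density proportional to the integrand of $I$. For $\lambda\ge1$ put
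\[
e^{\Delta(t)}=|F(1/L+it)/F(\lambda/L+it)|^2 .
\]
Then $I(\lambda)\ge\lambda^{-4}I\int e^{-\Delta}w$, so $I/I(\lambda)\le\lambda^4\int e^\Delta w$.

We have $\E e^{\Delta(t)}\le\lambda$. Weighting by $e^{\Delta(t)}$ shifts $Z$ by $\eta(u)=(e^{-u/L}-e^{-\lambda u/L})e^{itu}/u$, and $\int|\eta|\le\log\lambda$. This shift multiplies $H'w(t)$ by at most $\lambda^C$. Integrating over $t$, we obtain
\[
\E[H'I/I(\lambda)]\le\lambda^C\,\E H'\qquad(\lambda\ge1).
\]
By Plancherel's theorem $I(\lambda)\le U+e^{1-\lambda}I$. Hence $I/U\ge x=e^{\lambda-1}$ implies $I/I(\lambda)\ge x/2$. Therefore
\[
\E[H';\,I/U\ge x]\ll x^{-1}(1+\log x)^C\,\E H'\qquad(x\ge1),
\]
which gives $\E[H'(I/U)^\kappa]\ll\E H'$.
\end{proof}

\begin{proposition}\label{p:neg}
Let $0<\kappa<1$ and $0\le q\le1+\kappa/11$. If $G$ and $1/G$ are multipliers, then
\[
\E\bigl[|Y_G|^{-2\kappa}|Y_D|^{2q}\bigr]\ll\|1/G\|^{2\kappa}\|D\|^{2q}\,n^{-(1+q-\kappa)/2}.
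\]
Moreover $\E[e^{M/2}|Y_1|^{-1}]\ll n^{-1/4}$.
\end{proposition}
\begin{proof}
Normalize so that $\|1/G\|=\|D\|=1$. By H\"older's inequality it suffices to treat $q=0$ and $q\ge1$.

Condition on the noise in $(1,L/2]$, which determines $M$ and $U$. Then $Y_G$ is a constant plus $\int_{L/2}^LP_G(L-u)Z(du)$, and the integrand is known. So $Y_G$ and $Y_D$ are conditionally Gaussian, and $Y_G$ has variance at least $L^{-1}\int_0^{L/2}|P_G|^2$.

The function $P_{G_*}$ is the image of $P_G$ under the convolution operator with symbol $G_*/G$. This symbol is holomorphic and $O(1)$ on $\Re s>0$, so the operator is causal and bounded on $L^2[0,L/2]$. The conditional variance of $Y_G$ is therefore $\gg U$. By conditional H\"older's inequality and the equivalence of Gaussian moments,
\[
\E\bigl[|Y_G|^{-2\kappa}|Y_D|^{2q}\bigr]\ll\E\bigl[U^{-\kappa}|Y_D|^{2q}\bigr].
\]
By \eqref{e:i2}, \eqref{e:R}, \eqref{e:K} and Lemma \ref{l:U}, the right side is
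\[
\ll\E[I^{-\kappa}K_{3/2}^q]+L^{-1}.
\]

Let $\delta=\kappa/11$. H\"older's inequality gives $K_{3/2}\le K_{5/4}^{1-\delta}K_4^\delta\ll K_{5/4}^{1-\delta}I^\delta$. With $c=2(\kappa-q\delta)>0$, the last expectation is thus
\[
\ll n^{-(q-\kappa)/2}\,\E\bigl[e^{-cM}(\sqrt n\,e^{-2M}I)^{-c/2}(\sqrt nK_{5/4})^{q(1-\delta)}\bigr].
\]
Since $q(1-\delta)<1$ and $\E e^{-cM}\asymp n^{-1/2}$, the first assertion follows from \eqref{e:Q1}. In the same way
\[
\E[e^{M/2}|Y_1|^{-1}]\ll\E[e^{M/2}I^{-1/2}]\ll n^{-1/4}.\qedhere
\]
\end{proof}
By H\"older's inequality, the bound is locally uniform in $\kappa$ for fixed $q\le1$.

\subsection{A limit theorem}
\begin{proposition}\label{p:limit}
There is a non-zero $\sigma$-finite measure space carrying a non-zero, non-atomic measure $\mu$ on $\R$, with $\int(1+|t|)^{1/2}d\mu<\infty$, for which the following holds. Given $\mu$, let $\cN_G$ be centred circularly symmetric jointly Gaussian variables with covariances $\int G(it)\overline{G'(it)}\,d\mu$. Let $\langle\cdot\rangle$ denote integration over both $\cN$ and $\mu$. Then, for fixed $D$ and $\Phi\in C_c(\mathbb C^2)$,
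\begin{equation}\label{e:lim}
\sqrt n\,\E\,\Phi(n^{1/4}Y_1,n^{1/4}Y_D)\longrightarrow\langle\Phi(\cN_1,\cN_D)\rangle .
\end{equation}
This also holds, with a finite limit, in the following two cases, where $0<\kappa<1$:
\begin{itemize}
\item $\Phi(z,w)$ is continuous for $z\ne0$ and is $O(|z|^{-2\kappa}|w|^2)$;
\item $\Phi(z,w)=|z+w|^{-2\kappa}$, and $1/(1+D)$ is a multiplier.
\end{itemize}
\end{proposition}
\begin{proof}
We work under $\Q=\Q_{1/2}$, along any sequence $L\to\infty$.

\emph{Step 1: the measure $\mu$.} For fixed $j$, the density of $\Q$ on $\sigma(\xi_1,\dots,\xi_j)$ is
\[
\frac1{2\,\E e^{-M/2}}\int_{M_j}^\infty e^{-x/2}\,\PP(M_{n-j}\le y)\big|_{y=x-B_j}\,dx .
\]
By (C) this converges and is $O_j(1+|B_j|)$. So $\xi$ converges in law in $\R^{\mathbb N}$. By Skorokhod's theorem we may suppose that it converges almost surely, independently of a single copy of $F^\circ$.

By \eqref{e:Q2}, $M$ converges in probability to the supremum $M_\infty<\infty$ of the limiting walk. Since $\E_\Q|\xi_i|\ll1$, the function $\Lambda(\lambda/L+it)$ converges in probability, locally uniformly in $t\ne0$, to the corresponding function $\Lambda_\infty(it)$. On $\R\setminus\{0\}$, \eqref{e:gmc} implies the same statement for $F^\circ$, with a limit $\mathfrak m^\circ$. Put
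\[
\mu(dt)=t^{-2}|e^{\Lambda_\infty(it)}|^2\,\mathfrak m^\circ(dt),\qquad\mu(\{0\})=0 .
\]
No mass of $\mu_{L,\lambda}$ escapes to $0$, by \eqref{e:Q2}. At infinity,
\[
\int_{|t|>x}(1+|t|)^{1/2}d\mu_{L,\lambda}\ll x^{-1/4}e^{C\xi_0^*}W_0\qquad(x\ge1).
\]
Hence, for every multiplier $G$ and every $\lambda>0$,
\begin{equation}\label{e:mu}
|G(\lambda/L+it)|^2\mu_{L,\lambda}(dt)\longrightarrow|G(it)|^2\mu(dt)
\end{equation}
weakly in probability. Let $v$ be the mass of the limit.

\emph{Step 2: the variance.} Put $\varphi(x)=n^{1/4}P_G(Lx)$. By Plancherel's theorem and \eqref{e:mu}, $2\lambda\int_0^\infty|\varphi|^2e^{-2\lambda x}dx\to v$ for every $\lambda$. The continuity theorem for Laplace transforms, applied along almost surely convergent subsequences, gives $\int_0^x|\varphi|^2\to vx$ in probability. In particular $v_L:=\sqrt n\,V_G\to v$.

We claim that
\[
\eps_L:=\sup_{0\le x\le1,\ t\in\R}\Bigl|\int_0^x\varphi(y)e^{-ity}dy\Bigr|\longrightarrow0
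\]
in probability. For $\lambda=1,2,\dots$, Poisson's formula in the half-plane $\Re z>\frac12$ gives
\[
\Bigl|\int_0^\infty\varphi(y)e^{-(\lambda+iLt)y}dy\Bigr|^2\ll_\lambda\int\frac{|G|^2\,d\mu_{L,1/2}(t')}{1+L^2(t-t')^2}.
\]
This tends to $0$ uniformly in $t$, because the limit in \eqref{e:mu} is finite and non-atomic. The functions $e^{-\lambda y}$ span a dense subspace of $L^2((0,\infty),e^ydy)$, and the indicators $1_{[0,x]}$, $x\le1$, form a compact subset of that space. Since $\int|\varphi|^2e^{-y}dy$ is tight, the claim follows.

\emph{Step 3: the Gaussian law.} Put $y=n^{1/4}Y_G$. With $D'=G-G(0)$ we have
\[
R_G=\frac1L\int_0^LP_G-\frac1L\int_0^LP_{D'}+R_{D'} .
\]
The last two terms have $L^2(\PP)$ norm $O(L^{-1/2})$ by \eqref{e:hyp}, and $d\Q/d\PP\ll\sqrt n$. So $|n^{1/4}R_G|\le\eps_L$, up to an error that tends to $0$ in $L^2(\Q)$.

In the direction $\eta(u)=L^{-1}\overline{\varphi(1-u/L)}$, $1<u\le L$, we have
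\[
\partial_\eta y=\int_0^{1-1/L}|\varphi|^2,\qquad|\partial_\eta v_L|\le2\eps_Lv_L,\qquad|\partial_\eta M|\le2\eps_L .
\]
The second bound holds because the Fourier transform of $\eta$ is bounded by $2\eps_L$.

Take a real $H\in C_c^1(\R^2)$, and for $|x|\le1$ put
\[
\Theta_x=H(v_L,M)\exp\bigl(2ix\Re y+(x^2-1)v_L\bigr).
\]
Apply \eqref{e:ibp} to $e^{-M/2}\Theta_x$. On the support of $H$, both $v_L$ and $\eps_L\le v_L^{1/2}$ are bounded. Therefore, uniformly in $x$,
\[
\E_\Q[\bar y\,\Theta_x]=ix\,\E_\Q[v_L\Theta_x]+o(1).
\]
Replacing $x$ by $-x$ and conjugating gives the same formula for $\E_\Q[y\Theta_x]$. Hence $\frac d{dx}\E_\Q\Theta_x=o(1)$, and comparing $x=1$ with $x=0$,
\[
\E_\Q[H(v_L,M)e^{2i\Re y}]=\E_\Q[H(v_L,M)e^{-v_L}]+o(1).
\]
Taking for $G$ all linear combinations of $1$ and $D$, we see that $(M,n^{1/4}Y_1,n^{1/4}Y_D)$ converges in law to $(M_\infty,\cN_1,\cN_D)$.

\emph{Step 4: removing the weight.} The left side of \eqref{e:lim} equals $\sqrt n\,\E e^{-M/2}\cdot\E_\Q[e^{M/2}\Phi]$. Since $|\Phi(z,w)|^2\ll|z|^{-1}$, the last assertion of Proposition \ref{p:neg} shows that $e^{M/2}\Phi$ is bounded in $L^2(\Q)$. This proves \eqref{e:lim}, the measure being $e^{M_\infty/2}\lim\sqrt n\,\E e^{-M/2}$ times the limiting probability.

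In the two further cases, use Proposition \ref{p:neg} with $G=1$, $q=1$ and with $G=1+D$, $q=0$ respectively. Its bound remains valid when $\kappa$ is moved slightly in either direction or $q$ is slightly increased. So the regions where $n^{1/4}|Y_G|$ is very small or very large, or $n^{1/4}|Y_D|$ is very large, contribute uniformly little.
\end{proof}

\section{The geometric factor}\label{s:geo}
Let $k>0$. Put $\psi(x)=\E|P(x)|^{2k}$ for $x\ge0$ and $\psi(x)=1$ for $x<0$. For multipliers with $G(0)=1$ define
\[
\beta(z)=|1+z|^{2k}-1-2k\Re z,\qquad\cB_L(G)=\E\bigl[|Y_1|^{2k}\beta(Y_{G-1}/Y_1)\bigr].
\]
With $\theta=\min(1,2k)$ and $w=|z|+|z'|$, we have
\[
|\beta(z)-\beta(z')|\ll|z-z'|^\theta\bigl(w^{2-\theta}+w^{\max(2,2k)-\theta}\bigr).
\]
Apply H\"older's inequality, together with Proposition \ref{p:high} if $k>1$, or Proposition \ref{p:neg} with $\kappa=1-k$ and $q=1$ if $k<1$. We get
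\begin{equation}\label{e:B}
|\cB_L(G)-\cB_L(G')|\ll\|G-G'\|^\theta(\|G\|+\|G'\|)^C\,\cE_k(L).
\end{equation}
Note that $\cB_L(1)=0$. For $k<1$, Proposition \ref{p:limit} gives
\[
\cB_L(G)/\cE_k(L)\longrightarrow\cB_\infty(G):=\bigl\langle|\cN_1|^{2k}\beta(\cN_{G-1}/\cN_1)\bigr\rangle .
\]

\begin{proposition}\label{p:geo}
The function $\psi$ is locally absolutely continuous for large $L$, and there is $g\ge0$ such that
\begin{align}
\psi'(L)&=gk^2L^{k^2-1}+O(L^{k^2-2}+\cE_k(L)/L),\label{e:psi1}\\
\psi(L)&=g\bigl(L^{k^2}+k^3L^{k^2-1}\bigr)+O(\cE_k(L)).\label{e:psi2}
\end{align}
If $k<1$, the error in \eqref{e:psi2} is $(c_k^0+o(1))\cE_k(L)$, where
\begin{equation}\label{e:c0}
c_k^0=-(1-k)\Gamma(k)\Bigl\langle\mu(\R)^{k-2}\Bigl(\mu(\R)^2-\Bigl|\int e^{-it}d\mu\Bigr|^2\Bigr)\Bigr\rangle .
\end{equation}
This function is holomorphic for $0<\Re k<1$ and tends to $-\infty$ as $k\downarrow0$.
\end{proposition}
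\begin{proof}
Separating the smallest variable gives
\[
P^{(a)}(1)=1+\int_a^1P^{(u)}(1-u)\,Z(du),
\]
a conformal martingale as $a$ decreases. Apply It\^o's formula to $(|z|^2+\eps)^k$ and let $\eps\to0$. When $k<1$, Proposition \ref{p:neg} justifies dominated convergence. After scaling we obtain, for almost all large $L$,
\[
L\psi'(L)=k^2\,\E\bigl[|P(L)|^{2k-2}|P(L-1)|^2\bigr]\ge0 .
\]
Put $z=P(L-1)/P(L)-1=Y_{e^{-s}-1}/Y_1$. The identity becomes
\begin{equation}\label{e:ode}
L\psi'(L)-k^2\psi(L)=-k\bigl(\psi(L)-\psi(L-1)\bigr)+r(L),
\end{equation}
where
\[
r(L)=\E\bigl[|Y_1|^{2k}(k^2|z|^2-k\beta(z))\bigr]\ll\cE_k(L)
\]
as in \eqref{e:B}.

The left side of \eqref{e:ode} is $L^{k^2+1}(L^{-k^2}\psi)'$. Since $\psi$ increases, we first get $\psi\ll L^{k^2}$ and $\psi'\ll L^{k^2-1}$. The right side is therefore $O(L^{k^2-1}+\cE_k)$. Hence $\psi=gL^{k^2}+O(L^{k^2-1}+\cE_k)$ for some $g$, and \eqref{e:psi1} follows. Substitute \eqref{e:psi1} in \eqref{e:ode} and integrate again:
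\[
\psi(L)=g(L^{k^2}+k^3L^{k^2-1})-L^{k^2}\!\int_L^\infty\frac{r(x)\,dx}{x^{k^2+1}}+O\Bigl(L^{k^2-2}+\frac{\cE_k(L)}L\Bigr).
\]
This proves \eqref{e:psi2}.

If $k<1$, then $r/\cE_k$ converges by Proposition \ref{p:limit}, and $c_k^0$ is $-k^{-2}$ times its limit. With $\cN'=\cN_{e^{-s}}$, the limit is
\[
\bigl\langle k^2|\cN_1|^{2k-2}|\cN'|^2-k^2|\cN_1|^{2k}-k(|\cN'|^{2k}-|\cN_1|^{2k})\bigr\rangle .
\]
Given $\mu$, both variables have variance $v=\mu(\R)$, and their correlation is $\varrho=v^{-1}\int e^{-it}d\mu$. The Gaussian integral equals $k^2(1-k)\Gamma(k)v^k(1-|\varrho|^2)$, which gives \eqref{e:c0}. The integral in \eqref{e:c0} is finite for all $k\in(0,1)$, so it is holomorphic in the strip. Since $\mu$ is non-atomic, $|\varrho|<1$. Fatou's lemma and the pole of $\Gamma$ give the last assertion.
\end{proof}

\section{Proof of the Theorem}\label{s:proof}

\subsection{Primes and noise}
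For $b^{1/3}\le a\le b$ put
\[
A_{a,b}(s)=\prod_{\log p\le a}\bigl(1-f(p)p^{-1/2-s/b}\bigr)^{-1}\exp\int_a^be^{-su/b}Z(du),
\]
with the two factors independent. Let $\|\cdot\|_{[r]}$ be defined like $\|\cdot\|$, but on $\Re s\ge-r$. Below, $N$ denotes an arbitrarily large constant, and exponents $C$ do not depend on $N$.

\begin{lemma}\label{l:couple}
Fix $r\ge1$ and $q>0$, and let $b\ge4(r+1)$. Then $\E\|A_{a,b}^{\pm1}\|_{[r]}^q\ll b^C$. There is a coupling, independent of $q$, $r$ and $N$, for which
\[
\E\|A_{a,b}-A_{b,b}\|_{[r]}^q\ll b^{-N}.
\]
\end{lemma}
\begin{proof}
For $\Re s\ge-r-1$ and $\log p\le b$ we have $|p^{-1/2-s/b}|\le\min(p^{-1/4},e^{r+1}p^{-1/2})$. By independence, $\E|A_{a,b}(s)|^{\pm q}\ll b^C$ uniformly in this half-plane.

Take a planar Brownian motion $\mathbf b$ with $\E|\mathbf b_t|^2=t$, and set $Z((a,u])=\mathbf b_{\log(u/a)}$. For the successive primes $p>e^a$, run $\mathbf b$ until it has moved a distance $p^{-1/2}$, and call the increment $f(p)/\sqrt p$. These $f(p)$ are independent and uniform. The durations are independent, with mean $1/p$ and variance $O(p^{-2})$.

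Let $t(u)$ be the total duration for $a<\log p\le u$. By the prime number theorem,
\[
\E\Bigl|\sum_{a<\log p\le u}\frac{f(p)}{\sqrt p}-Z((a,u])\Bigr|^2=\E|t(u)-\log(u/a)|\ll b^{-N}.
\]
The higher powers of these primes contribute $O(e^{-a/2})$ in $L^2$ to $\log A_{b,b}$. So partial summation gives
\[
\|\log A_{a,b}(s)-\log A_{b,b}(s)\|_2\ll(1+|s|)b^{-N}.
\]
We may assume $q>12$. From $|e^x-e^y|^q\le|x-y|(|e^x|+|e^y|)^q$ we get
\[
\E|A_{a,b}(s)-A_{b,b}(s)|^q\ll(1+|s|)b^{-N}.
\]
By subharmonicity, $\|G\|_{[r]}^q$ is at most a constant times the area integral of $|G(s)|^q(1+|s|)^{-q/4}$ over $\Re s\ge-r-1$. Both assertions follow.
\end{proof}

Fix $k>-1$ and a large integer $J_0$. Put
\[
A_J=A_{e^J,e^J},\quad A_J'=A_{e^{J-1},e^J},\quad L_J=e^{-J}L,\quad J_1=\lfloor\tfrac12\log L\rfloor .
\]
When $A_J$ and $A_J'$ are used as multipliers, they are taken independent of $P$. We will use the elementary inequality
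\begin{equation}\label{e:el}
\bigl||z|^{2k}-|z'|^{2k}\bigr|\ll|z-z'|^\eps\bigl(|z|^{2k-\eps}+|z'|^{2k-\eps}\bigr)\qquad(0<\eps\le1).
\end{equation}

\begin{lemma}\label{l:chain}
Uniformly for $J_0<J\le J_1$,
\begin{align*}
\E|Y_{A_J'}(L_J)|^{2k}&=\E|Y_{A_{J-1}}(L_{J-1})|^{2k}+O(1/L),\\
\Psi_k(X)&=\E|Y_{A_{J_1}}(L_{J_1})|^{2k}+O(1/L).
\end{align*}
\end{lemma}
\begin{proof}
Let
\[
S_J=\sum_m\frac{f(m)}{\sqrt m}\,P^{(e^J)}(L-\log m),
\]
where $m$ runs over the integers composed of primes with $\log p\le e^J$. For $A=A_{a,b}$ take the right-continuous version of $h_A$, which has orthogonal increments. By scaling, the variable
\[
Y_A(L_J)+h_A(L_J)-A(0)
\]
can be realized as $S_J$ when $A=A_J$, and as $S_{J-1}$ when $A=A_J'$. By Rankin's trick,
\[
\E|h_A(L_J)-A(0)|^2\le e^{-2L_J}\E|A(-1)|^2\ll L^{-N}.
\]

Next take $a=e^{J_1}$ and $b=L$. Then $S(X)=h_{A_{b,b}}(1)$ and $S_{J_1}=h_{A_{a,b}}(1)$. By orthogonality, both functions satisfy
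\[
\E|h(1)-h(x)|^2\ll L^2(1-x)+X^{-1/2}\qquad(\tfrac12\le x\le1).
\]
By Lemma \ref{l:couple}, the expected square of their distance in $L^2[0,1]$ is $O(L^{-2N})$. Averaging over $1-L^{-N}\le x\le1$ gives $\E|S(X)-S_{J_1}|^2\ll L^{2-N}$.

The lemma now follows from \eqref{e:el}, with $\eps$ small, and H\"older's inequality, provided every moment of order greater than $-2$ of these variables is $O(L^C)$. For positive orders this follows from \eqref{e:hyp}, Lemma \ref{l:couple} and \eqref{e:cg}. For negative orders, note that each variable has an independent summand with density $O(L)$. This summand is either $Z((L-\log2,L])$ or $\sum_{X/2<p\le X}f(p)/\sqrt p$. The density bound for the latter follows by integrating its characteristic function, a product of Bessel functions.
\end{proof}

\subsection{Changing one block}
Let $A$ be $A_J$ or $A_J'$, and put $G=A/A(0)$. Suppose first that $k>0$. There is a real measure $\Pi_A$ on $[0,\infty)$ with
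\begin{equation}\label{e:Pi}
\int e^{-su}d\Pi_A(u)=\E\bigl[|A(0)|^{2k}G(s)\bigr],\qquad\int e^{ru}d|\Pi_A|\ll e^{CJ},
\end{equation}
provided $e^J\ge4(r+1)$. Indeed, the expectation factors. With $x=f(p)/\sqrt p$, the prime $p$ contributes masses $\E[|1-x|^{-2k}(1-x)x^j]$ at the points $je^{-J}\log p$. These masses are $1+O(1/p)$ for $j=0$ and $O(p^{-\max(j,2)/2})$ for $j\ge1$. The noise in $A_J'$ contributes
\begin{equation}\label{e:block}
e^{k^2}\exp\Bigl(k\int_{1/e}^1(e^{-su}-1)\frac{du}u\Bigr),
\end{equation}
which is $e^{k^2}$ times the transform of a compound Poisson law.

For deterministic $G$ with $G(0)=1$, the difference
\[
\E|Y_G|^{2k}-\cB_L(G)=\psi(L)+2k\,\E\bigl[|Y_1|^{2k}\Re(Y_{G-1}/Y_1)\bigr]
\]
is a real-affine function of $h_G\in L^2[0,L]$. It is continuous, because $\E|Y_1|^{4k-2}<\infty$. It therefore commutes with the two averages in \eqref{e:Pi}, and so
\[
\E|Y_A|^{2k}=\E\bigl[|A(0)|^{2k}\cB_L(G)\bigr]+\int\bigl(\psi(L-u)-\cB_L(e^{-us})\bigr)d\Pi_A(u).
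\]
Put
\begin{align*}
\cM_L(u)&=g\bigl(L^{k^2}+k^2(k-u)L^{k^2-1}\bigr),\\
\chi_L(u)&=\psi(L-u)-\cM_L(u)-\cB_L(e^{-us}).
\end{align*}
The remainder $\cR_L(A):=\E|Y_A|^{2k}-\int\cM_L\,d\Pi_A$ is then given by
\begin{equation}\label{e:rem}
\cR_L(A)=\E\bigl[|A(0)|^{2k}\cB_L(G)\bigr]+\int\chi_L\,d\Pi_A .
\end{equation}
For $k<0$ we simply put $\cR_L(A)=\E|Y_A|^{2k}$.

\begin{lemma}\label{l:step}
We have $\cR_L(A_{J_0})\ll\cE_k(L)$ and, uniformly for $J>J_0$,
\[
\cR_L(A_J)-\cR_L(A_J')\ll e^{-NJ}\cE_k(L).
\]
If $|k|<1$ and $J$ is fixed, then $\cR_L(A_J)/\cE_k(L)$ tends to a limit $c_{k,J}$.
\end{lemma}
\begin{proof}
Let $k>0$. The first term of \eqref{e:rem} satisfies both bounds, by \eqref{e:B}, Lemma \ref{l:couple} and H\"older's inequality. For the second term, we have $\chi_L(0)\ll\cE_k(L)$ by \eqref{e:psi2}, and
\[
|\chi_L(u)-\chi_L(u')|\ll e^{Cu}(u-u')^{\theta/4}\cE_k(L)\qquad(0\le u'\le u).
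\]
For the part $\cB_L$ this follows from \eqref{e:B}, since $\|e^{-us}-e^{-u's}\|\ll e^u(u-u')^{1/4}$. For the rest it follows from \eqref{e:psi1} if $u\le L/2$. If $u>L/2$, it follows from the crude bound $\psi(L-u)-\psi(L-u')\ll L^C(u-u')^{\theta/2}$ given by \eqref{e:hyp}.

Choose $r=C+2$, and take $J_0$ large enough for Lemma \ref{l:couple}. The function $e^{-r|u|}\chi_L(|u|)/\cE_k(L)$ is H\"older continuous and integrable, uniformly in $L$. The measure $e^{ru}d(\Pi_{A_J}-\Pi_{A_J'})$ has total variation $O(e^{CJ})$. By Lemma \ref{l:couple} its Fourier transform is $O(e^{-NJ}(1+|t|)^{1/4})$. Mollifying the function at scale $\delta$, we get
\[
\int\chi_L\,d(\Pi_{A_J}-\Pi_{A_J'})\ll\bigl(e^{CJ}\delta^{\theta/4}+e^{-NJ}\delta^{-2}\bigr)\cE_k(L).
\]
Take $\delta=e^{-NJ/3}$. As $N$ is arbitrary, the bounds follow. If $k<1$, dominated convergence gives
\begin{equation}\label{e:cJ}
c_{k,J}=\E\bigl[|A_J(0)|^{2k}\cB_\infty(G)\bigr]+\int\bigl(c_k^0-\cB_\infty(e^{-us})\bigr)d\Pi_{A_J}(u).
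\end{equation}

Now let $k<0$. Proposition \ref{p:neg} gives $\E|Y_G|^{2k}\ll\|1/G\|^2\cE_k(L)$. If $G(0)=G'(0)=1$, then \eqref{e:el} and Proposition \ref{p:neg}, with $q=\eps/2$ and $\kappa=\eps/2-k\in(0,1)$, give
\begin{equation}\label{e:dir}
\E|Y_G|^{2k}-\E|Y_{G'}|^{2k}\ll\|G-G'\|^\eps(\|1/G\|+\|1/G'\|)^2\cE_k(L).
\end{equation}
The bounds again follow from Lemma \ref{l:couple}. Proposition \ref{p:limit} and dominated convergence give
\begin{equation}\label{e:cneg}
c_{k,J}=\Gamma(1+k)\,\E\Bigl\langle\Bigl(\int|A_J(it)|^2d\mu\Bigr)^k\Bigr\rangle .
\end{equation}
This proves the lemma.
\end{proof}

\subsection{Summing over the blocks}
Let $k>0$, and let $m_J$ and $m_Ju_J$ be the mass and first moment of $\Pi_{A_J}$. By \eqref{e:block}, $\Pi_{A_J'}$ has mass $e^{k^2}m_{J-1}$ and mean $u_{J-1}/e+k(1-1/e)$. It follows that
\[
\int\cM_{L_J}\,d\Pi_{A_J'}=\int\cM_{L_{J-1}}\,d\Pi_{A_{J-1}} .
\]
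So for either sign of $k$, Lemma \ref{l:chain} gives
\begin{equation}\label{e:link}
\cR_{L_J}(A_J')=\cR_{L_{J-1}}(A_{J-1})+O(1/L).
\end{equation}
Since $\cE_k(L_J)\ll\cE_k(L)$ for $J\le J_1$, telescoping with Lemma \ref{l:step} yields
\begin{equation}\label{e:tel}
\cR_{L_{J_1}}(A_{J_1})=\cR_{L_J}(A_J)+O\bigl(e^{-NJ}\cE_k(L)+L^{-1}\log L\bigr)
\end{equation}
for $J_0\le J\le J_1$. Taking $J=J_0$ shows that the left side is $O(\cE_k(L))$. If $|k|<1$, let $L\to\infty$ and then $J\to\infty$. The left side is then $(c_k+o(1))\cE_k(L)$, where
\begin{equation}\label{e:ck}
c_k=\lim_{J\to\infty}c_{k,J}=c_{k,J}+O(e^{-NJ}).
\end{equation}

It remains to evaluate the main term when $k>0$. With $x=f(p)/\sqrt p$, we have
\[
\E|1-x|^{-2k}=\sum_j\frac{d_k(p^j)^2}{p^j},\qquad
\E\frac{x\,|1-x|^{-2k}}{1-x}=\frac1k\sum_j\frac{j\,d_k(p^j)^2}{p^j}.
\]
Mertens' formulas, with the error term of the prime number theorem, give
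\[
m_J=a_ke^{(\gamma+J)k^2}+O(e^{-NJ}),\qquad e^J(k-u_J)=b_k/k+O(e^{-NJ}).
\]
Therefore
\[
\int\cM_{L_{J_1}}d\Pi_{A_{J_1}}=a_ke^{\gamma k^2}g\,\bigl(L^{k^2}+kb_kL^{k^2-1}\bigr)+O(1/L).
\]
With Lemma \ref{l:chain}, this proves the formulas in (a), (b) and (c), where $\gamma_k=e^{\gamma k^2}g$, subject to the assertions about the constants.

\subsection{The constants}
The lower bound $\Psi_k(X)\gg L^{k^2}$ of \cite{BHS} shows that $\gamma_k>0$.

Let $k<0$. By \eqref{e:cneg}, Jensen's inequality and Lemma \ref{l:couple},
\[
c_{k,J}\gg\E\|A_J\|^{2k}\gg e^{-CJ}.
\]
Taking $N>C$ and $J$ large in \eqref{e:ck}, we see that $c_k>0$.

The right side of \eqref{e:cJ} is holomorphic for $0<\Re k<1$. By \eqref{e:link}, the same expression with $A_J'$ in place of $A_J$ equals $c_{k,J-1}$ for real $k$, and hence throughout the strip. The estimate for $\beta$ and the bounds in \eqref{e:Pi} hold locally uniformly for complex $k$, with $\theta=\min(1,2\Re k)$. So does the bound $\langle|\cN_1|^{2\Re k-2}|\cN_D|^2\rangle\ll\|D\|^2$. The proof of Lemma \ref{l:step}, applied to \eqref{e:cJ}, thus gives $c_{k,J}-c_{k,J-1}\ll e^{-J}$ locally uniformly in the strip. Hence $c_k$ is holomorphic there.

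Now let $0<k\le\frac14$. For $A=A_J$ or $A_J'$ we have
\[
\lim_{L\to\infty}\frac{\cR_L(A)}{\cE_k(L)}=c_k^0\,\E|A(0)|^{2k}+\lim_{L\to\infty}\frac{\E\bigl[|A(0)|^{2k}(|Y_G|^{2k}-|Y_1|^{2k})\bigr]}{\cE_k(L)} .
\]
The bound \eqref{e:dir} holds uniformly for these $k$ with $\eps=1$, since then $\kappa\in[\frac14,\frac12]$. So, uniformly in $k$, the last limit is $O(1)$ for $A=A_{J_0}$, and its values at $A_J$ and $A_J'$ differ by $O(e^{-J})$. By Lemma \ref{l:couple} we also have
\[
\E|A_{J_0}(0)|^{2k}=1+O(k),\qquad\E|A_J(0)|^{2k}-\E|A_J'(0)|^{2k}\ll ke^{-J}.
\]
Summing over $J$ gives $c_k=(1+O(k))c_k^0+O(1)$. By Proposition \ref{p:geo} this tends to $-\infty$ as $k\downarrow0$.

Finally we prove (d). Write $S(X)=S'+\sum_{X/2<p\le X}f(p)/\sqrt p$. Since $\E|S'|^2\le1+L$, we can fix the $f(p)$ with $p\le X/2$ so that $|S'|^2\le1+L$. The remaining terms have comparable lengths, with total $\gg\sqrt X/L$. For large $X$ they can therefore be chosen, not all collinear, so that $S(X)=0$. At this point of the torus the map $S(X)$ is a submersion. Hence $\PP(|S(X)|<\eps)\gg_X\eps^2$ for small $\eps$, and $\Psi_k(X)=\infty$ for $k\le-1$. \qed

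\section{Generalizations}
Nothing in Section \ref{s:proof} is affected if finitely many Euler factors are removed. Theorem \ref{t:main} therefore holds for the partial sums of any fixed Dirichlet $L$-function of modulus $q$. The factor $\gamma_k$ is unchanged, $a_k$ and $b_k$ are defined by restricting \eqref{e:ab} to $(m,q)=1$, and $c_k$ depends on $q$.

Two questions are left open. In the Gaussian model, \eqref{e:c0} shows that the second term is negative for every $k\in(0,1)$. For the primes we have proved this only for small $k$, and we have not excluded isolated zeros of $c_k$. We also have not shown that the error term in part (a) is best possible.

\end{document}
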